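\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\pv}{p.v.}

\begin{document}

\title[The radius of analyticity of critical knots]{On the radius of analyticity of critical points of the M\"obius energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blatt and Vorderobermeier showed that critical points of the M\"obius energy are analytic. We prove that they are uniformly analytic. After a single M\"obius transformation, the arc-length parametrization of a critical knot extends holomorphically to a disc of radius $c/V(x)$ around every point $x$. Here $V$ is the energy density and $c$ is an absolute constant, independent of the energy, the knot class and the dimension. The order of this radius is optimal. It follows that critical knots of bounded energy are compact modulo M\"obius transformations, and that only finitely many critical values lie below any given bound. The proof combines a balance of forces with an ordinary differential equation for the complexified knot.
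\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A closed string that carries an electric charge pushes itself apart. If the string is knotted, it cannot open up into a circle, and it comes to rest in a position which displays the knot. Knot energies turn this experiment into a variational problem, with the aim of finding distinguished representatives of each knot class. Two basic questions about the equilibria are how regular they are and whether they can degenerate.

Let $\gamma:\R/L\Z\to\R^n$, $n\geq2$, be a simple closed curve parametrized by arc-length, and let $\mathcal D$ be the distance on $\R/L\Z$. The \emph{M\"obius energy} of O'Hara \cite{OH91} is
\[
\E(\gamma)=\iint_{(\R/L\Z)^2}\left(\frac1{|\gamma(x)-\gamma(y)|^2}-\frac1{\mathcal D(x,y)^2}\right)\dd x\dd y ,
\]
extended to other regular parametrizations by invariance. Freedman, He and Wang \cite{FHW94} proved that it is invariant under M\"obius transformations and has a minimizer in every prime knot class. It is finite exactly for curves of class $H^{3/2}$ \cite{B12a}. By a \emph{critical point} we mean a curve as above which has finite energy and whose first variation $\delta\E(\gamma;h)$ vanishes for all smooth $h$. Besides the minimizers, there are the symmetric examples of \cite{KK93,BGRM25}.

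The regularity theory was developed in \cite{FHW94,H00,R12}, and Blatt, Reiter and Schikorra \cite{BRS16} proved that all critical points are smooth. The last step was taken by Blatt and Vorderobermeier.

\begin{thm}[\cite{BV19}]\label{thm:BV}
Every critical point of $\E$ is real analytic.
\end{thm}

This theorem gives no lower bound for the radius of analyticity, and there are two obstacles to such a bound. The first is that the M\"obius group is not compact, so a normalization is needed. The second is more serious. One part of a knot might shrink relative to another, and no M\"obius transformation can undo this. Kusner and Sullivan \cite{KS98} conjectured that minimizing sequences in composite knot classes degenerate in this way. Blatt's $\varepsilon$-regularity theorem \cite{B20} bounds all derivatives in terms of $n$, the energy, and the smallest scale on which energy concentrates, but it does not bound that scale.

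We show that the second obstacle does not occur among critical points, and that their analyticity is governed by absolute constants. The unit of length is provided by O'Hara's regularized potential
\begin{equation}\label{eq:V}
V(x):=\lim_{\delta\downarrow0}\left(\int_{\mathcal D(x,y)>\delta}\frac{\dd y}{|\gamma(y)-\gamma(x)|^2}-\frac2\delta\right).
\end{equation}
Unless $\gamma$ is a round circle, $V$ is positive. The measure $V\dd x$ is M\"obius invariant, and
\begin{equation}\label{eq:EV}
\E(\gamma)=4+\int_0^L V(x)\dd x .
\end{equation}
Our main result is the following.

\begin{thm}\label{thm:main}
There are absolute constants $c>0$ and $C<\infty$ with the following properties. Let $n\geq2$, let $\gamma:\R/L\Z\to\R^n$ be a critical point of $\E$ which is not a round circle, and put
\[
N:=V+\frac{|V'|}{V}+|\gamma''| .
\]
\begin{enumerate}
\item[(i)] For every $x$, the functions $\gamma$ and $V$ extend holomorphically to the disc $|z-x|<c/N(x)$. On this disc
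\begin{equation}\label{eq:bounds}
|\gamma'(z)-\gamma'(x)|\leq\tfrac12,\qquad |V(z)-V(x)|\leq\tfrac12V(x).
\end{equation}
\item[(ii)] There is a M\"obius image of $\gamma$ in $\R^n$ whose arc-length parametrization satisfies $N\leq CV$ at every point.
\end{enumerate}
\end{thm}

Thus, after one M\"obius transformation, the radius of analyticity at $x$ is at least an absolute constant times $1/V(x)$. No bound or smallness of the energy is assumed. In terms of the energy alone we obtain two corollaries.

\begin{cor}\label{cor:global}
There is an absolute constant $C$ such that every critical point of energy $E$ has a M\"obius image of length one whose arc-length parametrization satisfies
\[
\|\partial^{k+1}\gamma\|_{L^\infty}\leq k!\,e^{CkE}\quad\text{for all }k\geq0,\qquad \int_0^1|\gamma''|\dd x\leq CE .
\]
This curve lies in an affine subspace of dimension at most $e^{CE}$.
\end{cor}

\begin{cor}\label{cor:compact}
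Let $\Lambda<\infty$. For each $n$, the set of critical points in $\R^n$ with $\E\leq\Lambda$ is compact in $C^\infty$ modulo M\"obius transformations. In all dimensions together, $\E$ has only finitely many critical values in $[4,\Lambda]$.
\end{cor}

By Cauchy's estimate, a disc on which \eqref{eq:bounds} holds has radius at most $(|V'|/V+|\gamma''|)^{-1}(x)$. So Theorem \ref{thm:main}(i) is sharp wherever $V$ is not the dominant term of $N$. The radius $1/V$ cannot be improved either, even for knots of large energy.

\begin{prop}\label{prop:sharp}
There are a constant $A<\infty$ and critical points $\gamma_m$ in $\R^3$ with $\E(\gamma_m)\to\infty$ such that no closed M\"obius image of any $\gamma_m$ extends to all the discs $|z-x|<A/V(x)$ with the bounds \eqref{eq:bounds}.
\end{prop}

We do not know whether the exponential dependence on $E$ in Corollary \ref{cor:global} is optimal. Our results concern critical points rather than minimizing sequences, so they do not decide the conjecture of Kusner and Sullivan. Theorem \ref{thm:BV} enters the proof as the qualitative starting point of an a priori estimate.

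After \cite{BV19}, analyticity was proved for other energies of O'Hara \cite{V20}, for generalized integral Menger curvature \cite{SV21}, for fractional integro-differential equations \cite{B22}, and for planar curves that minimize $\E$ under constraints \cite{MW26}. We are not aware of an earlier uniform radius or compactness theorem for all critical points of $\E$ below a given energy.

Several of our tools have a history. Proofs of analyticity by extension to the complex domain go back to Lewy \cite{L29}, Hopf \cite{H32} and Morrey \cite{M58}. Conservation laws are a standard means of controlling necks of harmonic maps \cite{P96} and Willmore surfaces \cite{LR18}, and Martino and Wang \cite{MW26} derive balancing identities from M\"obius invariance in their planar problem. The description of $V$ as an excess length is due to Doyle and Schramm (see \cite{KS98}), and O'Hara \cite{OH20} used $V$ as a M\"obius invariant weight. The Hilbert transform in Section \ref{sec:decomposition} reflects He's observation \cite{H00} that the gradient of $\E$ has principal part $(-\Delta)^{3/2}$, up to a constant.

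\subsubsection*{\textbf{Plan of the article.}}
In Section \ref{sec:prelim} we send a point of the knot to infinity. The resulting curve is described by its displacement $u$ from a line and by the measure $\mu$ of its excess length. In Section \ref{sec:force} we show that no force is transmitted across any point of a critical knot. Section \ref{sec:decomposition} splits this identity into two parts. The normal part controls $u$. The tangential part says that the portions of $\mu$ on the two sides of a point repel each other, and that only $u$ can compensate for this. In Section \ref{sec:excess} we conclude that $\mu$ cannot spread out, which is the central estimate. Section \ref{sec:potential} turns it into a local bound for $V$. In Section \ref{sec:complex} we rewrite the Euler--Lagrange equation as a holomorphic ordinary differential equation and use it to continue the knot. The results stated above are proved in Section \ref{sec:proof}.

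\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and standard tools}

The letters $c$ and $C$ denote positive absolute constants that may change from line to line. They depend neither on the curve nor on $n$. Constants hidden in the symbol $O(\cdot)$ may depend on the curve.

For $a,b\in\C^n$ we write $a\cdot b=\sum a_jb_j$ and $a^2=a\cdot a$, while $|a|$ is the Hermitian norm. If $a$ is a complex multiple of a real vector, then $|a^2|=|a|^2$, and therefore
\begin{equation}\label{eq:nonzero}
|(a+b)^2|\geq\tfrac13|a|^2\qquad\text{whenever }|b|\leq\tfrac14|a| .
\end{equation}
We put $I_q(x)=(x-q)/|x-q|^2$ and $I=I_0$. A M\"obius transformation $T$ with conformal factor $|T'|$ satisfies $|Tx-Ty|^2=|T'(x)||T'(y)||x-y|^2$.

The Hilbert transform
\[
\Hil u(t)=\frac1\pi\int_0^\infty\frac{u(t-z)-u(t+z)}z\dd z
\]
is an isometry of $L^2(\R,\R^n)$, commutes with differentiation, and satisfies $\Hil^2=-1$. By the theorems of M.~Riesz and Marcinkiewicz--Zygmund it is bounded on $L^{3/2}(\R,\R^n)$, with a norm independent of $n$. The maximal function of a finite measure $\mu$ on $\R$ satisfies
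\begin{equation}\label{eq:weak}
M(t):=\sup_{r>0}\frac{\mu([t-r,t+r])}r,\qquad |\{M>\lambda\}|\leq\frac{C\mu(\R)}\lambda .
\end{equation}
For these facts see \cite{G14}.

\subsection{Open knots and their excess length}

A \emph{knot} $\Gamma$ is a smooth embedded circle in $\R^n\cup\{\infty\}$. It is \emph{open} if $\infty\in\Gamma$, \emph{closed} otherwise, and \emph{round} if it is a circle or a line. We always parametrize $\Gamma\cap\R^n$ by arc-length. The potential of an open knot is defined by \eqref{eq:V} with $\mathcal D(x,y)=|x-y|$.

If $\beta$ is a smooth unit speed arc with $\beta(0)=0$ and $\beta'(0)=e$, Taylor's formula gives
\begin{equation}\label{eq:inversion}
I(\beta(s))=\frac es+\frac{\beta''(0)}2+s\,g(s)
\end{equation}
with $g$ smooth near $0$. Consequently an open knot has an asymptotic line $a+\R e$, $|e|=1$, and its parametrization $\gamma:\R\to\R^n$ has the form
\[
\gamma=a+\gamma_1e+u,\qquad u\cdot e=0,\qquad u(s)=O(|s|^{-1}),\qquad\gamma'(s)=e+O(s^{-2}).
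\]
In particular $\gamma$ is bi-Lipschitz and $u\in H^1\cap L^{3/2}$. The \emph{excess length} of $\Gamma$ is the finite nonnegative measure
\[
\dd\mu:=(1-\gamma_1')\dd s,\qquad\text{with total mass }\ell=\ell(\Gamma):=\mu(\R).
\]
We have $\ell=0$ only for lines. Since $|u'|^2=1-(\gamma_1')^2\leq2(1-\gamma_1')$,
\begin{equation}\label{eq:umu}
\|u'\|_{L^2}^2\leq2\ell,\qquad|u(t)-u(s)|^2\leq2(t-s)\,\mu([s,t])\quad\text{for }s<t.
\end{equation}

Parts (a) and (b) of the next lemma are known, see \cite{KS98,OH20}.

\begin{lem}\label{lem:V}
Let $\Gamma$ be a knot and $p\in\Gamma\cap\R^n$.
\begin{enumerate}
\item[(a)] $V_\Gamma(p)=\ell(I_p\Gamma)$. If $\Gamma$ is open, then $V_{I_q\Gamma}(0)=\ell(\Gamma)$ for every $q\in\R^n$.
\item[(b)] $|T'(p)|\,V_{T\Gamma}(Tp)=V_\Gamma(p)$ for every M\"obius transformation with $Tp\neq\infty$.
\item[(c)] If $\Gamma$ is open, then for all $x\in\R$ and $r>0$
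\[
\frac1{|\gamma(x\pm r)-\gamma(x)|}\leq\int_r^\infty\frac{\dd y}{|\gamma(x\pm y)-\gamma(x)|^2}\leq\frac1r+V(x).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The integral in \eqref{eq:V} is the length of a subarc of $I_p\Gamma$. By \eqref{eq:inversion}, the $e$-coordinates of its end points differ by $2/\delta+O(\delta)$. This proves the first claim in (a), and the second follows because $I\circ I_q$ is a translation. Part (b) holds because $I_{Tp}\circ T\circ I_p^{-1}$ is a similarity of ratio $1/|T'(p)|$.

For an open knot we have
\begin{equation}\label{eq:Vopen}
V(x)=\int_\R\left(\frac1{(\gamma(y)-\gamma(x))^2}-\frac1{(y-x)^2}\right)\dd y
\end{equation}
with a nonnegative integrand. This gives the second inequality in (c). The first follows from $|\gamma(x\pm y)-\gamma(x)|\leq|\gamma(x\pm r)-\gamma(x)|+y-r$.
\end{proof}

\subsection{Critical knots}

A vector field $h$ along a knot is \emph{admissible} if it is $C^1$ and piecewise smooth, where $\R^n\cup\{\infty\}$ is regarded as a sphere. With $\Delta=\gamma(z)-\gamma(y)$ we set
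\[
B_h(y,z):=\frac1{|\Delta|^2}\left(\gamma'(y)\cdot h'(y)+\gamma'(z)\cdot h'(z)-2\,\frac{\Delta\cdot(h(z)-h(y))}{|\Delta|^2}\right).
\]
The expression $B_h\dd y\dd z$ is the variation in direction $h$ of the M\"obius invariant density $|\gamma'(y)||\gamma'(z)||\Delta|^{-2}\dd y\dd z$. It is therefore M\"obius invariant itself. On a closed knot, the bracket is $O(|y-z|^2)$ if $h$ is smooth between $y$ and $z$, and $O(|y-z|)$ in any case. Hence $B_h$ is absolutely integrable.

By \cite{BRS16}, the first variation at a closed knot is a continuous linear functional on $H^{3/2}\cap H^{1,\infty}$, given by $\delta\E(\gamma;h)=\iint B_h$. Admissible fields can be approximated in this space by smooth ones. So a closed knot is a critical point if and only if
\begin{equation}\label{eq:critical}
\iint B_h\dd y\dd z=0\qquad\text{for all admissible }h .
\end{equation}
We call any knot with this property \emph{critical}. The notion is M\"obius invariant, and by Theorem \ref{thm:BV} all critical knots are analytic.

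\section{Integrated form of the first variation of $\E$}\label{sec:force}

Let $P_x^\perp b=b-(b\cdot\gamma'(x))\gamma'(x)$. The Euler--Lagrange equation of \cite{FHW94} has the kernel
\[
K(x,y):=\frac{2P_x^\perp(\gamma(y)-\gamma(x))}{((\gamma(y)-\gamma(x))^2)^2}-\frac{\gamma''(x)}{(\gamma(y)-\gamma(x))^2}.
\]
From $(\gamma')^2=1$ we get $(\gamma(y)-\gamma(x))^2=(y-x)^2+O(|y-x|^4)$, and Taylor's formula gives
\begin{equation}\label{eq:residue}
K(x,y)=\frac{P_x^\perp\gamma'''(x)}{3(y-x)}+O(1).
\end{equation}
The first identity below says that the force between the two halves of a critical open knot is balanced by the tension at the point which separates them.

\begin{prop}\label{prop:force}
Let $\Gamma$ be an open critical knot. For every $x\in\R$,
\begin{gather}
\lim_{\delta\downarrow0}\Bigg(\iint_{\substack{y<x<z\\ z-y>\delta}}\frac{\Delta}{|\Delta|^4}\dd y\dd z-\frac{\gamma'(x)}\delta\Bigg)=\frac12V(x)\gamma'(x),\label{eq:force}\\
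\pv\int_\R K(x,y)\dd y=0.\label{eq:EL}
\end{gather}
\end{prop}

\begin{proof}
Put
\[
J_\delta(x):=\gamma'(x)\int_{|y-x|>\delta}\frac{\dd y}{|\gamma(y)-\gamma(x)|^2}-2\iint_{\substack{y<x<z\\ z-y>\delta}}\frac{\Delta}{|\Delta|^4}\dd y\dd z .
\]
For $y<x<z$ and $w=z-y\leq1$,
\[
\frac\Delta{|\Delta|^4}=\frac{\gamma'(x)}{w^3}+\frac{(y+z-2x)\gamma''(x)}{2w^3}+O\Big(\frac1w\Big).
\]
Over $\{\delta<w\leq1\}$ the first term integrates to $(1/\delta-1)\gamma'(x)$ and the second to zero, by symmetry. The third is integrable. The first summand of $J_\delta$ is $(2/\delta+V(x)+O(\delta))\gamma'(x)$. Hence $J_\delta$ converges locally uniformly to a continuous function $J$.

Let $b\in\R^n$, and let $\phi$ be a primitive of an arbitrary function in $C_c^\infty(\R)$. The field $h=\phi b$ is admissible, because an inversion turns a constant field into a smooth field that vanishes to second order at the image of $\infty$. Writing $\phi(z)-\phi(y)=\int_y^z\phi'$ and using Fubini's theorem, we find
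\[
\iint_{|z-y|>\delta}B_h\dd y\dd z=2\int_\R\phi'(x)\,b\cdot J_\delta(x)\dd x .
\]
By \eqref{eq:critical} the left-hand side tends to zero. Thus $J=0$, which is \eqref{eq:force}.

Differentiation gives $P_x^\perp J_\delta'(x)=-\int_{|y-x|>\delta}K(x,y)\dd y$. The left-hand side tends to zero in the sense of distributions, and the right-hand side converges locally uniformly by \eqref{eq:residue}. This proves \eqref{eq:EL}.
\end{proof}

\section{Decomposition of the balance of forces}\label{sec:decomposition}

Throughout this section $\Gamma$ is an open critical knot, $M$ is the maximal function of its excess length, and $t$ is a point with $M(t)\leq\frac12$. For $y,z>0$ we write
\[
Y:=\gamma(t-y)-\gamma(t)=-\eta e+v_-,\qquad Z:=\gamma(t+z)-\gamma(t)=\zeta e+v_+ ,
\]
so that $\eta=y-\mu([t-y,t])$, $\zeta=z-\mu([t,t+z])$, $v_-=u(t-y)-u(t)$ and $v_+=u(t+z)-u(t)$. Then
\begin{equation}\label{eq:comparable}
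\tfrac y2\leq\eta\leq y,\qquad\tfrac z2\leq\zeta\leq z,\qquad|v_-|\leq y,\qquad|v_+|\leq z .
\end{equation}
If $\mu_-$ and $\mu_+$ denote the two halves of $\mu$ in the variables $y$ and $z$, then
\begin{equation}\label{eq:split}
\dd y=\eta'\dd y+\dd\mu_-(y),\qquad\dd z=\zeta'\dd z+\dd\mu_+(z).
\end{equation}
The function $\eta$ need not be monotone, but it runs from $0$ to $\infty$. So the substitution rule $\int_0^\infty F(\eta(y))\eta'(y)\dd y=\int_0^\infty F(\eta)\dd\eta$ holds, and likewise for $\zeta$.

We apply Proposition \ref{prop:force} with the roles of $\gamma(t)$ and $\infty$ exchanged.

\begin{lem}\label{lem:identity}
Let $D_\delta:=\{(y,z)\in(0,\infty)^2:1/\eta+1/\zeta>\delta\}$. Then
\begin{equation}\label{eq:identity}
\lim_{\delta\downarrow0}\left(\iint_{D_\delta}k\dd y\dd z-\frac e\delta\right)=\frac\ell2\,e,\qquad\text{where }k:=\frac{|Y|^2Z-|Z|^2Y}{|Z-Y|^4}.
\end{equation}
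\end{lem}

\begin{proof}
The knot $\tilde\Gamma=I_{\gamma(t)}\Gamma$ is open and critical. We parametrize it so that $\tilde\gamma(0)=0$ and $\tilde\gamma'(0)=e$. By Lemma \ref{lem:V}(a), its potential at $0$ is $\ell$. Define $\tilde y,\tilde z>0$ by $\tilde\gamma(-\tilde y)=I(Y)$ and $\tilde\gamma(\tilde z)=I(Z)$. Then $|\mathrm d\tilde y|=|Y|^{-2}\dd y$ and $|\mathrm d\tilde z|=|Z|^{-2}\dd z$, and $\tilde\Delta=I(Z)-I(Y)$ has norm $|Z-Y|/(|Y||Z|)$. Therefore
\[
\frac{\tilde\Delta}{|\tilde\Delta|^4}\dd\tilde y\dd\tilde z=k\dd y\dd z .
\]
Now \eqref{eq:force} for $\tilde\Gamma$ at $0$ is \eqref{eq:identity}, with the domain $\{\tilde y+\tilde z>\delta\}$ in place of $D_\delta$.

By \eqref{eq:inversion} we have $1/\eta=\tilde y+O(\tilde y^3)$ and $1/\zeta=\tilde z+O(\tilde z^3)$. So in the $(\tilde y,\tilde z)$-plane the two domains differ only where $\tilde y+\tilde z=\delta+O(\delta^3)$. This set has area $O(\delta^4)$, and the integrand is $O(\delta^{-3})$ on it.
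\end{proof}

\subsection{Form of the tangential part}

\begin{prop}\label{prop:tangential}
If $M(t)\leq\frac12$, then
\[
\iint_{a<t<b}\frac{(t-a)(b-t)}{(b-a)^3}\dd\mu(a)\dd\mu(b)\leq C\,Q(t),\qquad Q(t):=\int_\R\frac{|u(t+z)-u(t)|^2}{z^2}\dd z .
\]
\end{prop}

\begin{proof}
We have
\[
k\cdot e=\frac{\eta\zeta(\eta+\zeta)+\zeta|v_-|^2+\eta|v_+|^2}{((\eta+\zeta)^2+|v_+-v_-|^2)^2}.
\]
With $k_0:=\eta\zeta/(\eta+\zeta)^3$, it follows from \eqref{eq:comparable} that
\[
\iint|k\cdot e-k_0|\dd y\dd z\leq C\iint\frac{|v_-|^2+|v_+|^2}{(y+z)^3}\dd y\dd z\leq C\,Q(t).
\]
We insert \eqref{eq:split} into $\iint_{D_\delta}k_0\dd y\dd z$ and obtain four terms. In the variables $\alpha=1/\eta$ and $\beta=1/\zeta$, the term without $\mu_\pm$ is
\[
\iint_{D_\delta}k_0\,\eta'\zeta'\dd y\dd z=\iint_{\substack{\alpha,\beta>0\\ \alpha+\beta>\delta}}\frac{\dd\alpha\dd\beta}{(\alpha+\beta)^3}=\frac1\delta .
\]
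Since $\int_0^\infty k_0\dd\eta=\int_0^\infty k_0\dd\zeta=\frac12$, the two mixed terms converge to half the masses of $\mu_+$ and $\mu_-$, by monotone convergence. Their sum tends to $\ell/2$. These three terms cancel $1/\delta$ and $\ell/2$ in \eqref{eq:identity}, and we are left with
\[
\iint k_0\dd\mu_-\dd\mu_+\leq C\,Q(t).
\]
Finally, $k_0\geq\frac14\,yz/(y+z)^3$ by \eqref{eq:comparable}.
\end{proof}

\subsection{Form of the normal part}

\begin{prop}\label{prop:normal}
Let $\Pi_t(r):=\int_\R(r+|s-t|)^{-2}\dd\mu(s)$. If $M(t)\leq\frac12$, then
\[
|\Hil u(t)|\leq C\,S(t),\qquad S(t):=\int_\R|u(t+z)-u(t)|\,\Pi_t(|z|)\dd z .
\]
\end{prop}

\begin{proof}
We will use the inequality $\mu([t-r,t+r])\leq4r^2\,\Pi_t(r)$. The component of $k$ orthogonal to $e$ is $k^\perp=(|Y|^2v_+-|Z|^2v_-)/|Z-Y|^4$. By \eqref{eq:comparable},
\[
\left|k^\perp-\frac{\eta^2v_+-\zeta^2v_-}{(\eta+\zeta)^4}\right|\leq C\,\frac{|v_-|^3+|v_+|^3}{(y+z)^4}.
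\]
The integral of the right-hand side is at most $C\,S(t)$. Indeed, \eqref{eq:umu} gives
\[
\int_0^\infty\frac{|v_+|^3}{z^3}\dd z\leq2\int_0^\infty|v_+|\,\frac{\mu([t,t+z])}{z^2}\dd z\leq8\,S(t),
\]
and the same holds for $v_-$.

In $\iint_{D_\delta}\eta^2v_+(\eta+\zeta)^{-4}\dd y\dd z$ we split $\mathrm dy$ as in \eqref{eq:split}. The part with $\mu_-$ is bounded by $C\iint|v_+|(y+z)^{-2}\dd\mu_-(y)\dd z\leq C\,S(t)$. In the other part we integrate in $\eta$, using the primitive $\eta^3/(3\zeta(\eta+\zeta)^3)$. The result is
\[
\int_0^\infty v_+(z)\,g_\delta(\zeta(z))\dd z,\qquad g_\delta(\zeta):=\frac1{3\zeta}\min\{1,(\delta\zeta)^{-3}\}.
\]
We have $|g_\delta'(\zeta)|\leq C/\zeta^2$ uniformly in $\delta$, and hence $|g_\delta(\zeta(z))-g_\delta(z)|\leq C\mu([t,t+z])/z^2$. So replacing $g_\delta(\zeta(z))$ by $g_\delta(z)$ costs at most $C\,S(t)$.

The term with $v_-$ is treated in the same way. Altogether,
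\[
\left|\iint_{D_\delta}k^\perp\dd y\dd z-\int_0^\infty\big(u(t+z)-u(t-z)\big)g_\delta(z)\dd z\right|\leq C\,S(t).
\]
As $\delta\downarrow0$, the first integral tends to $0$ by Lemma \ref{lem:identity}. The second tends to $-\frac\pi3\Hil u(t)$ by dominated convergence.
\end{proof}

\section{Estimate of the excess length}\label{sec:excess}

The next theorem says that a critical open knot stays within distance $C\ell$ of its asymptotic line, and that most of its excess length lies on an arc of length $C\ell$.

\begin{thm}\label{thm:tight}
Let $\Gamma$ be an open critical knot with $\ell=1$, and let $s_0$ satisfy $\mu((-\infty,s_0])=\frac12$. Then
\begin{gather}
\|u\|_{L^\infty}+\|u\|_{L^{3/2}}\leq C,\label{eq:ubound}\\
\mu(\{s:|s-s_0|>R\})\leq CR^{-1/6}\qquad\text{for all }R>0.\label{eq:tight}
\end{gather}
\end{thm}

\begin{proof}
For $0<\lambda\leq\frac12$ let $G_\lambda:=\{M\leq\lambda\}$. By \eqref{eq:weak}, $|\R\setminus G_\lambda|\leq C/\lambda$.

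We first prove \eqref{eq:ubound}. Let $t\in G_{1/2}$. Integration by parts gives
\[
\Pi_t(r)=\int_0^\infty\frac{2\mu([t-\rho,t+\rho])}{(r+\rho)^3}\dd\rho\leq\min\Big\{\frac{M(t)}r,\frac1{r^2}\Big\},
\]
and by \eqref{eq:umu}
\begin{equation}\label{eq:increment}
|u(t+z)-u(t)|\leq\min\big\{2\|u\|_{L^\infty},\,(2M(t))^{1/2}|z|\big\}.
\end{equation}
We bound this minimum by the geometric mean. Proposition \ref{prop:normal} then yields
\[
|\Hil u(t)|\leq C\|u\|_{L^\infty}^{1/2}M(t)^{1/4}\int_0^\infty r^{1/2}\min\Big\{\frac{M(t)}r,\frac1{r^2}\Big\}\dd r\leq C\|u\|_{L^\infty}^{1/2}M(t)^{3/4}.
\]
The weak type estimate \eqref{eq:weak} implies $\int_{G_{1/2}}M^{9/8}\dd t\leq C$. The complement of $G_{1/2}$ has measure at most $C$, so each of its points lies within distance $C$ of $G_{1/2}$. Since $\|(\Hil u)'\|_{L^2}=\|u'\|_{L^2}\leq\sqrt2$, we have $|\Hil u|\leq C(1+\|u\|_{L^\infty}^{1/2})$ on the complement. Therefore
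\[
\|u\|_{L^{3/2}}\leq C\|\Hil u\|_{L^{3/2}}\leq C\big(1+\|u\|_{L^\infty}^{1/2}\big).
\]
On the other hand, $\|u\|_{L^\infty}\leq\|u\|_{L^{3/2}}+\|u'\|_{L^2}$. Both norms in \eqref{eq:ubound} are finite, so these two inequalities prove \eqref{eq:ubound}.

To prove \eqref{eq:tight}, we integrate Proposition \ref{prop:tangential} over $G_\lambda$. We split the integral defining $Q$ at $|z|=\rho$. For $|z|\leq\rho$ we use $\|u(\cdot+z)-u\|_{L^2}\leq\sqrt2\,|z|$. For $|z|>\rho$ and $t\in G_\lambda$, \eqref{eq:increment} gives
\[
|u(t+z)-u(t)|^2\leq(2\lambda)^{1/4}|z|^{1/2}\,|u(t+z)-u(t)|^{3/2}.
\]
With \eqref{eq:ubound} and the choice $\rho=\lambda^{1/6}$, this leads to
\begin{equation}\label{eq:Qsmall}
\int_{G_\lambda}Q(t)\dd t\leq C\rho+C\lambda^{1/4}\rho^{-1/2}\leq C\lambda^{1/6}.
\end{equation}

It suffices to treat $R\geq C$. Choose $\lambda=C/R\leq\frac12$ such that $|\R\setminus G_\lambda|\leq R/4$. If $b-a\geq R$, then $G_\lambda$ meets the middle half of $[a,b]$ in a set of measure at least $(b-a)/4$. Hence
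\[
\int_{G_\lambda\cap(a,b)}\frac{(t-a)(b-t)}{(b-a)^3}\dd t\geq\frac3{64}.
\]
By Fubini's theorem, Proposition \ref{prop:tangential} and \eqref{eq:Qsmall},
\[
(\mu\otimes\mu)\big(\{(a,b):b-a\geq R\}\big)\leq CR^{-1/6}.
\]
The set on the left contains the disjoint sets $(-\infty,s_0]\times(s_0+R,\infty)$ and $(-\infty,s_0-R)\times[s_0,\infty)$. Their total measure is $\frac12\mu(\{|s-s_0|>R\})$.
\end{proof}

\section{Estimate of the potential $V$}\label{sec:potential}

Theorem \ref{thm:tight} still allows tiny tangles far away from $s_0$. We exclude them by applying the theorem a second time, with another point at infinity.

\begin{prop}\label{prop:harnack}
There is an absolute constant $r_1>0$ with the following property. Let $\Gamma$ be a critical knot that is not round, and let $p\in\Gamma$. Then there is a M\"obius transformation $T$ with $Tp=0$ such that $\hat\Gamma=T\Gamma$ is open and, with $\hat\gamma(0)=0$, its potential satisfies
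\[
\hat V(0)=1,\qquad\hat V\leq4\quad\text{on }[-r_1,r_1].
\]
\end{prop}

\begin{proof}
After a M\"obius transformation and a shift of the parameter we may assume $p=\infty$, $\ell=1$, $s_0=0$ and $\gamma(0)=0$. Then $|x|-1\leq|\gamma(x)|\leq|x|$. We take $T=I$. By Lemma \ref{lem:V}, $\hat V(0)=1$, and the potential of $\hat\Gamma$ at $I(\gamma(x))$ is $|\gamma(x)|^2V(x)$. The images of $[R_1,\infty)$ and $(-\infty,-R_1]$ both have length at least $1/R_1$. It is therefore enough to find an absolute constant $R_1$ such that $|\gamma(x)|^2V(x)\leq4$ for $|x|\geq R_1$.

Suppose that this fails for some $R_1$. The function $|\gamma(x)|^2V(x)$ is continuous and tends to $1$ as $|x|\to\infty$. So there is an $x$ with $|x|\geq R_1$ and
\[
D^2V(x)=4,\qquad D:=|\gamma(x)|\geq R_1-1 .
\]
Let $\tilde T:=D^2I_{\gamma(x)}$. The knot $\tilde\Gamma=\tilde T\Gamma$ is open and critical, and its excess length $\tilde\mu$ has mass $4$. After scaling, Theorem \ref{thm:tight} applies to $\tilde\Gamma$ as well as to $\Gamma$.

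For a subarc $A$, let $\ex(A)$ be its length $|A|$ minus the distance of its end points. On $\Gamma$, the chord of $A$ has the component $|A|-\mu(A)$ in direction $e$, and its orthogonal component has norm at most $2\|u\|_{L^\infty}\leq C$. Consequently
\begin{equation}\label{eq:ex}
\ex(A)\leq\mu(A)\leq\ex(A)+\frac C{|A|}\qquad\text{if }|A|\geq8 .
\end{equation}
The same holds for $\tilde\mu$ on $\tilde\Gamma$.

Let $A_R:=\gamma([-R,R])$ with $8\leq R\leq D/4$. On $A_R$ we have $\frac12\leq|\tilde T'|\leq2$ and $\big||\tilde T'|-1\big|\leq CR/D$. So $\tilde T$ changes the length and the chord length of $A_R$ by at most $CR^2/D$, and \eqref{eq:ex} gives
\begin{equation}\label{eq:compare}
|\tilde\mu(\tilde TA_R)-\mu(A_R)|\leq\frac CR+\frac{CR^2}D .
\end{equation}

By \eqref{eq:tight} we can fix an absolute constant $R_0\geq8$ with three properties: $\mu(A_{R_0})\geq0.9$, some arc $\tilde A\subset\tilde\Gamma$ of length $2R_0$ has $\tilde\mu(\tilde A)\geq3.5$, and the first term on the right of \eqref{eq:compare} is at most $0.05$ for $R\geq R_0$. If $R_1$ exceeds a suitable absolute constant, then $D\geq20R_0$ and the second term is at most $0.05$ for $R\leq5R_0$.

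In that case $\tilde\mu(\tilde TA_{R_0})\geq0.8$. Since $0.8+3.5>4$, the arc $\tilde TA_{R_0}$ meets $\tilde A$. Both components of $\tilde T(A_{5R_0}\setminus A_{R_0})$ have length at least $2R_0$, so $\tilde A\subset\tilde TA_{5R_0}$. This gives
\[
3.5\leq\tilde\mu(\tilde TA_{5R_0})\leq\mu(A_{5R_0})+0.1\leq1.1,
\]
a contradiction.
\end{proof}

\section{Form of the Euler--Lagrange equation in the complex domain}\label{sec:complex}

For an open critical knot let $\varrho(x)$ be the supremum of all $r$ such that $\gamma$ extends holomorphically to $|z-x|<r$ with $|\gamma'(z)-\gamma'(x)|\leq\frac1{10}$. By Theorem \ref{thm:BV}, $\varrho$ has a positive lower bound on every bounded interval. The identity $(\gamma')^2=1$ persists for complex arguments.

Off the real axis the nonlocal equation \eqref{eq:EL} becomes an ordinary differential equation, whose coefficients are potentials of the real curve. This allows us to enlarge the domain of $\gamma$.

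\begin{lem}\label{lem:continuation}
There is an absolute constant $R$ such that every open critical knot with $V\leq R^{-5}$ and $\varrho\geq1$ on $[-R,R]$ satisfies $\varrho(0)\geq5$.
\end{lem}

\begin{proof}
We assume $\gamma(0)=0$ and take $R\geq240$ sufficiently large.

\emph{Step 1: Flatness.} Write $\gamma(R)-\gamma(-R)=d\,\nu$ with $d>0$ and $|\nu|=1$, and put $f(z):=\gamma(z)-z\nu$. Lemma \ref{lem:V}(c) at $x=-R$ gives $2R-d\leq4R^{-3}$. Hence $\int_{-R}^R|f'|^2\dd y=2(2R-d)\leq8R^{-3}$. Together with Lemma \ref{lem:V}(c) at $x=0$, this shows
\begin{equation}\label{eq:flat}
|f(y)|\leq\frac3R\ \text{ for }|y|\leq R,\qquad|\gamma(y)|\geq\frac R2\ \text{ for }|y|\geq R,\qquad\int_{|y|\geq R}\frac{\dd y}{|\gamma(y)|^2}\leq\frac4R .
\end{equation}
Since $\varrho\geq1$, the function $f$ is holomorphic on $\{|\re z|<10,\ |\im z|<1\}$, with $|f|\leq3$. We apply the two-constants theorem to the subharmonic function $\log|f|$ on both halves of this rectangle, and then Cauchy's estimates. This yields an absolute constant $\theta\in(0,1)$ such that
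\begin{equation}\label{eq:small}
|f|+|f'|+|f''|\leq CR^{-\theta}\qquad\text{on }\mathcal R:=\{|\re z|\leq6,\ |\im z|\leq\tfrac12\}.
\end{equation}

\emph{Step 2: The differential equation.} For $q\in\C^n$ we define, whenever the denominators do not vanish,
\[
U(q):=\int_\R\frac{\dd y}{(\gamma(y)-q)^2},\qquad W(q):=2\int_\R\frac{\gamma(y)-q}{((\gamma(y)-q)^2)^2}\dd y .
\]
By \eqref{eq:nonzero} and \eqref{eq:small}, the quotient $(\gamma(y)-\gamma(z))^2/(y-z)^2$ has no zeros on $\mathcal R\times\mathcal R$. Using also \eqref{eq:flat}, we see that $(\gamma(y)-\gamma(z))^2\neq0$ for real $y$ with $|y|\geq6$ and $z\in\mathcal R$ with $|\re z|\leq5$. Therefore
\[
\Phi(z):=\int_\R K(z,y)\dd y=P_z^\perp W(\gamma(z))-U(\gamma(z))\gamma''(z)
\]
is holomorphic on $\mathcal R_+:=\{|\re z|<5,\ 0<\im z<\frac12\}$.

The expansion \eqref{eq:residue} holds for complex arguments too. So $K(z,y)$ differs from $P_z^\perp\gamma'''(z)/(3(y-z))$ by a function that is holomorphic on $\mathcal R\times\mathcal R$. As $z\in\mathcal R_+$ tends to a real point $x\in(-5,5)$, the integral $\int_{-6}^6\dd y/(y-z)$ tends to its principal value at $x$ plus $\pi i$. Thus $\Phi-\frac{\pi i}3P_z^\perp\gamma'''$ extends continuously to $(-5,5)$, with boundary values $\pv\int K(x,y)\dd y$. These vanish by \eqref{eq:EL}, so the function vanishes identically. Since $\gamma'''\cdot\gamma'=-(\gamma'')^2$, we have shown that on $\mathcal R_+$
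\begin{equation}\label{eq:ODE}
\gamma'''=-(\gamma'')^2\gamma'+\frac3{\pi i}\Big(W(\gamma)-\big(W(\gamma)\cdot\gamma'\big)\gamma'-U(\gamma)\gamma''\Big).
\end{equation}

\emph{Step 3: The coefficients are small.} Let
\[
\Sigma:=\{|z|<5,\ \im z>\tfrac14\},\qquad\Omega:=\{z\nu+\xi:z\in\Sigma,\ \xi\in\C^n,\ |\xi|<\tfrac1{20}\}.
\]
For $q=z\nu+\xi\in\Omega$ and $y\in[-R,R]$ we have $\gamma(y)-q=(y-z)\nu+f(y)-\xi$, with $|f(y)-\xi|\leq\frac1{16}\leq\frac14|y-z|$. By \eqref{eq:nonzero} and \eqref{eq:flat}, $U$ and $W$ are holomorphic on $\Omega$. By the same estimates, they differ by at most $C/R$ from the corresponding integrals for the line $y\mapsto y\nu$.

The integrals for the line vanish by Cauchy's theorem, because \eqref{eq:nonzero} gives $|(y\nu-q)^2|\geq\frac13|y-z|^2$ for all $y$ in the closed lower half-plane. Hence $|U|+|W|\leq C/R$ on $\Omega$.

\emph{Step 4: Continuation.} Equation \eqref{eq:ODE} is a first order system $F'=\Psi(z,F)$ for $F=(f,f',f'')$. By Step 3, $\Psi$ is holomorphic for $z\in\Sigma$ and $|F|<\frac1{20}$, and there
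\[
|\Psi(z,F)|\leq C|F|+C/R .
\]
At $z_0=3i/8\in\Sigma\cap\mathcal R_+$ we have $|F(z_0)|\leq CR^{-\theta}$. By Gronwall's lemma along segments issuing from $z_0$, the solution exists on all of the convex set $\Sigma$ and satisfies $|F|\leq CR^{-\theta}$, provided $R$ is large. It agrees with the previous extension on $\Sigma\cap\mathcal R_+$.

We extend to the lower half-plane by $\gamma(\bar z)=\overline{\gamma(z)}$. Then $\gamma$ is holomorphic on $|z|<5$, with $|\gamma'(z)-\gamma'(0)|\leq CR^{-\theta}\leq\frac1{10}$.
\end{proof}

A standard point selection argument now gives a uniform neighborhood of every point.

\begin{thm}\label{thm:chart}
There is an absolute constant $r_0\in(0,\frac12]$ such that, in Proposition \ref{prop:harnack}, the functions $\hat\gamma$ and $\hat V$ extend holomorphically to $|z|<r_0$, with
\begin{equation}\label{eq:chart}
|\hat\gamma'(z)-\hat\gamma'(0)|\leq\tfrac1{10},\qquad|\hat V(z)-1|\leq\tfrac1{10}.
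\end{equation}
\end{thm}

\begin{proof}
We drop the hats. Let $R$ be the constant of Lemma \ref{lem:continuation}, and put
\[
m:=\sup_{|x|<r_1}\frac{r_1-|x|}{\varrho(x)}<\infty .
\]
Suppose that $m>\max\{R,2r_1R^5\}$. Choose $x_0$ such that $d:=r_1-|x_0|$ satisfies $\varrho(x_0)<2d/m$, and let $r:=d/(2m)$. If $|x-x_0|\leq Rr$, then $|x-x_0|\leq d/2$. For such $x$ we therefore have $\varrho(x)\geq r$ and $rV(x)\leq4r\leq R^{-5}$. Lemma \ref{lem:continuation}, applied to $r^{-1}\gamma(x_0+r\,\cdot)$, gives $\varrho(x_0)\geq5r>2d/m$, a contradiction. Hence $\varrho(0)>r_2$ for an absolute constant $r_2\in(0,1]$.

We extend $V$ to $|z|<r_2/20$ by the formula \eqref{eq:Vopen}. For $|y|\leq r_2/2$ the integrand equals
\[
\frac{1-a^2}{(y-z)^2a^2},\qquad a:=\int_0^1\gamma'(z_\sigma)\dd\sigma,\quad z_\sigma:=z+\sigma(y-z).
\]
Here $|a^2|\geq\frac13$ by \eqref{eq:nonzero}. Moreover, $1-a^2=\frac12\int_0^1\int_0^1(\gamma'(z_\sigma)-\gamma'(z_\tau))^2\dd\sigma\dd\tau$ has modulus at most $C|y-z|^2$, by Cauchy's estimate. For $|y|\geq r_2/2$, Lemma \ref{lem:V}(c) gives $|\gamma(y)|\geq r_2/3\geq4|\gamma(z)|$. So the integrand is bounded by $C|\gamma(y)|^{-2}$, and its integral over this range is at most $C$, by the same lemma.

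Thus $V$ is holomorphic on $|z|<r_2/20$, with $|V|\leq C$. By Cauchy's estimate, \eqref{eq:chart} holds on a smaller disc of absolute radius.
\end{proof}

We call such a transformation $T$ a \emph{chart at $p$}. In a chart, Lemma \ref{lem:V}(c) shows that
\begin{equation}\label{eq:onearc}
|\hat\gamma(y)|\leq r\leq\tfrac12\quad\Longrightarrow\quad|y|\leq2r\qquad(y\in\R).
\end{equation}

\section{Proof of the main theorem by a change of charts}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Gamma$ be the image of $\gamma$. By Theorem \ref{thm:BV} it is a closed critical knot.

(i) Let $p=\gamma(x)$, and let $T$ be a chart at $p$. The assertion is invariant under similarities, so we may assume $x=0$, $p=0$ and $V(0)=1$. Then $T0=0$ and $|T'(0)|=1$, which means that $I\circ T^{-1}\circ I$ is an isometry. After applying an orthogonal map to $\Gamma$ we therefore have
\[
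T^{-1}(y)=I(I(y)-b)=\frac{y-y^2b}{\omega(y)},\qquad\omega(y):=1-2\,b\cdot y+b^2y^2,
\]
for some $b\in\R^n$. Here $|b|=1/|T(\infty)|$, and the conformal factor of $T^{-1}$ is $1/\omega$. With matching orientations, Lemma \ref{lem:V}(b) gives, for small real $z$,
\begin{equation}\label{eq:transfer}
\gamma(s(z))=T^{-1}(\hat\gamma(z)),\quad V(s(z))=\omega(\hat\gamma(z))\hat V(z),\quad s(z):=\int_0^z\frac{\dd w}{\omega(\hat\gamma(w))}.
\end{equation}
Differentiating at $0$, we find
\[
\gamma''(0)=\hat\gamma''(0)-2P_0^\perp b,\qquad V'(0)=\hat V'(0)-2\,b\cdot\hat\gamma'(0).
\]
By \eqref{eq:chart}, $|\hat\gamma''(0)|+|\hat V'(0)|\leq C$. So $N(0)$ is comparable to $1+|b|$. In scale invariant form,
\begin{equation}\label{eq:N}
c\,\Big(1+\frac1{|T(\infty)|}\Big)\leq\frac{N(x)}{V(x)}\leq C\,\Big(1+\frac1{|T(\infty)|}\Big).
\end{equation}

The formulas for $T^{-1}$ and $\omega$ make sense for $y\in\C^n$. If $|b||y|\leq c$, then $|\omega(y)-1|+\|DT^{-1}(y)-\mathrm{Id}\|\leq C|b||y|$. Let $r:=\varepsilon/(1+|b|)$, with a small absolute constant $\varepsilon$. On $|z|<r$ the right-hand sides in \eqref{eq:transfer} are holomorphic, and $|s'-1|\leq\frac1{10}$. So $s$ is injective on this disc and its image contains $|s|<r/2$. There \eqref{eq:transfer} defines the required extensions. The bounds \eqref{eq:bounds} follow from \eqref{eq:chart} and the identity $\gamma'(s(z))=\omega(\hat\gamma(z))\,DT^{-1}(\hat\gamma(z))\,\hat\gamma'(z)$. By \eqref{eq:N}, $r/2\geq c/N(0)$.

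(ii) Let $\hat\Gamma$ be the image of $\Gamma$ in a chart at some point. Choose $q$ orthogonal to $\hat\gamma'(0)$ with $|q|=r:=r_0/4$. If $|\hat\gamma(y)|\leq2r$, then $|y|\leq4r$ by \eqref{eq:onearc}, and so $|\hat\gamma(y)-y\hat\gamma'(0)|\leq0.4\,r$ by \eqref{eq:chart}. It follows that $q$ has distance at least $r/2$ from $\hat\Gamma$. Thus
\[
\Gamma^*:=I_q\hat\Gamma
\]
is a closed knot of diameter at most $C$. Let $\sigma$ be the M\"obius invariant measure $V\dd x$. By \eqref{eq:chart}, the arcs $A_\pm:=I_q(\hat\gamma(\pm[r/2,r]))$ of $\Gamma^*$ satisfy
\begin{equation}\label{eq:twoarcs}
\sigma(A_\pm)\geq c,\qquad\operatorname{dist}(A_+,A_-)\geq c .
\end{equation}

Let $T$ be a chart for $\Gamma^*$ at an arbitrary point, and put $\delta:=|T(\infty)|>0$. By \eqref{eq:N} it remains to show $\delta\geq c$, so we may assume $\sqrt\delta\leq r_0/2$. The map $T^{-1}$ is $I_{T(\infty)}$ followed by a similarity, say of ratio $\lambda$. The knot $T\Gamma^*$ contains $0$ and $\infty$, and $T^{-1}$ maps these to two points of $\Gamma^*$ at distance $\lambda/\delta$. Hence $\lambda\leq C\delta$.

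The part of $T\Gamma^*$ outside the ball $|y|\leq\sqrt\delta$ has distance at least $\sqrt\delta/2$ from $T(\infty)$. It therefore corresponds to a subset of $\Gamma^*$ of diameter at most $4\lambda/\sqrt\delta\leq C\sqrt\delta$. The part inside the ball has $\sigma$-measure at most $5\sqrt\delta$, by \eqref{eq:onearc} and \eqref{eq:chart}. If $\delta$ were smaller than a certain absolute constant, the first part would meet both $A_+$ and $A_-$, and its diameter would contradict \eqref{eq:twoarcs}.
\end{proof}

For the corollaries we need the bi-Lipschitz estimate
\begin{equation}\label{eq:bilip}
\mathcal D(x,y)\leq e^{C\E(\gamma)}\,|\gamma(x)-\gamma(y)|
\end{equation}
for closed curves. It goes back to O'Hara; see \cite[Section 2.2]{B20}.

\begin{proof}[Proof of Corollary \ref{cor:global}]
The claim is clear for circles. Otherwise take the image from Theorem \ref{thm:main}(ii), scaled to length one. It satisfies $|\gamma''|+|(\log V)'|\leq CV$. By \eqref{eq:EV}, its total curvature and the oscillation of $\log V$ are at most $CE$, and $\min V\leq E$. Since $E\geq4$, it follows that $N\leq e^{CE}$. The bounds for the derivatives now follow from Theorem \ref{thm:main}(i) and Cauchy's estimates.

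For the last assertion let $|a|=1$ and $f=a\cdot\gamma$. We use \eqref{eq:critical} with $h=fa$, for which
\[
B_h=\frac{f'(y)^2+f'(z)^2}{|\Delta|^2}-2\,\frac{(f(z)-f(y))^2}{|\Delta|^4}.
\]
Let $w=z-y\in[-\frac12,\frac12]$. The bound for $\gamma''$ and \eqref{eq:bilip} give $0\leq|\Delta|^{-2}-w^{-2}\leq e^{CE}$ and $0\leq|\Delta|^{-4}-w^{-4}\leq e^{CE}w^{-2}$. So replacing $|\Delta|$ by $|w|$ changes $\iint B_h$ by at most $e^{CE}\|f'\|_{L^2}^2$. If $f_k$ are the Fourier coefficients of $f'$, Parseval's identity yields
\[
c\sum_{k\neq0}|k||f_k|^2\leq2\sum_{k\neq0}|f_k|^2\int_{-1/2}^{1/2}\Big(1-\frac{\sin^2(\pi kw)}{(\pi kw)^2}\Big)\frac{\dd w}{w^2}\leq e^{CE}\sum_{k\neq0}|f_k|^2 .
\]
Hence $f'=0$ as soon as $f_k=0$ for all $|k|\leq e^{CE}/c$. The vector space $\{a\cdot\gamma':a\in\R^n\}$ therefore has dimension at most $2e^{CE}/c+1$, and this is the dimension of the affine hull of $\gamma$.
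\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:compact}]
Let $\gamma_j$ be critical points in $\R^n$ with $\E(\gamma_j)\leq\Lambda$. We normalize them as in Corollary \ref{cor:global}, with $\gamma_j(0)=0$. By the Arzel\`a--Ascoli theorem a subsequence converges in $C^\infty$ to a curve $\gamma$, which is simple by \eqref{eq:bilip}. The energy and the first variation pass to the limit, so $\gamma$ is critical and $\E(\gamma)\leq\Lambda$.

Blatt \cite{B12b} proved a \L ojasiewicz--Simon inequality for $\E$. It states that for a smooth critical point $\gamma$ there are $\theta\in[0,1)$ and $C_\gamma<\infty$ such that
\[
|\E(\beta)-\E(\gamma)|^{1-\theta}\leq C_\gamma\|\nabla\E(\beta)\|_{L^2}
\]
for all $\beta$ in a $C^\infty$-neighborhood of $\gamma$, where $\nabla\E$ is the $L^2$-gradient. Thus $\E(\gamma_j)=\E(\gamma)$ for large $j$ in the subsequence. So the energies $\E(\gamma_j)$ cannot be pairwise distinct, and there are only finitely many critical values in $[4,\Lambda]$ for each $n$. By Corollary \ref{cor:global}, every such value already occurs in some dimension $n\leq e^{C\Lambda}$.
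\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
For odd $m\geq3$ consider the pretzel knot $P(3,\dots,3)$ with $m$ twisted bands. It is prime \cite{M84} and has bridge number $m$ \cite{BZ85}. By \cite{FHW94} its class contains a minimizer $\gamma_m$ of $\E$, which is a critical point.

We obtain a competitor by placing $m$ copies of one smooth band of unit size around a circle of radius comparable to $m$ and joining neighboring copies. This curve has length at most $Cm$ and thickness at least $c$, and every ball of radius $\rho\geq1$ contains a length of at most $C\rho$. Summing over dyadic annuli gives $V\leq C$. By \eqref{eq:EV}, $\E(\gamma_m)\leq Cm$.

By Milnor's theorem \cite{M50}, every closed M\"obius image of $\gamma_m$ has total curvature at least $2\pi m$. In particular $\E(\gamma_m)\geq cm$, by Corollary \ref{cor:global}. If such an image extends to all discs $|z-x|<A/V(x)$ with the bounds \eqref{eq:bounds}, then Cauchy's estimate gives $|\gamma''|\leq V/(2A)$. Integrating, we obtain $2\pi m\leq Cm/(2A)$. This is false once $A$ exceeds an absolute constant.
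\end{proof}

\begin{thebibliography}{BGRM25}

\bibitem[Bla12a]{B12a}
S.~Blatt.
\newblock Boundedness and regularizing effects of O'Hara's knot energies.
\newblock {\em J. Knot Theory Ramifications}, 21(1):1250010, 2012.

\bibitem[Bla12b]{B12b}
S.~Blatt.
\newblock The gradient flow of the M\"obius energy near local minimizers.
\newblock {\em Calc. Var. Partial Differential Equations}, 43:403--439, 2012.

\bibitem[Bla20]{B20}
S.~Blatt.
\newblock The gradient flow of the M\"obius energy: $\varepsilon$-regularity and consequences.
\newblock {\em Anal. PDE}, 13(3):901--941, 2020. arXiv:1601.07023.

\bibitem[Bla22]{B22}
S.~Blatt.
\newblock Analyticity for solution of fractional integro-differential equations.
\newblock {\em Nonlinear Anal.}, 224, 2022.

\bibitem[BGRM25]{BGRM25}
S.~Blatt, A.~Gilsbach, P.~Reiter, and H.~von der Mosel.
\newblock Stability of knot equivalence at low regularity, and symmetric critical knots for the M\"obius energy.
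\newblock arXiv:2512.02998, 2025.

\bibitem[BRS16]{BRS16}
S.~Blatt, P.~Reiter, and A.~Schikorra.
\newblock Harmonic analysis meets critical knots. Critical points of the M\"obius energy are smooth.
\newblock {\em Trans. Amer. Math. Soc.}, 368(9):6391--6438, 2016.

\bibitem[BV19]{BV19}
S.~Blatt and N.~Vorderobermeier.
\newblock On the analyticity of critical points of the M\"obius energy.
\newblock {\em Calc. Var. Partial Differential Equations}, 58, 2019. arXiv:1805.05739.

\bibitem[BZ85]{BZ85}
M.~Boileau and H.~Zieschang.
\newblock Nombre de ponts et g\'en\'erateurs m\'eridiens des entrelacs de Montesinos.
\newblock {\em Comment. Math. Helv.}, 60:270--279, 1985.

\bibitem[FHW94]{FHW94}
M.~H. Freedman, Z.-X. He, and Z.~Wang.
\newblock M\"obius energy of knots and unknots.
\newblock {\em Ann. of Math. (2)}, 139(1):1--50, 1994.

\bibitem[Gra14]{G14}
L.~Grafakos.
\newblock {\em Classical Fourier analysis}.
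\newblock Springer, New York, third edition, 2014.

\bibitem[He00]{H00}
Z.-X. He.
\newblock The Euler-Lagrange equation and heat flow for the M\"obius energy.
\newblock {\em Comm. Pure Appl. Math.}, 53(4):399--431, 2000.

\bibitem[Hop32]{H32}
E.~Hopf.
\newblock \"Uber den funktionalen, insbesondere den analytischen Charakter der L\"osungen elliptischer Differentialgleichungen zweiter Ordnung.
\newblock {\em Math. Z.}, 34(1):194--233, 1932.

\bibitem[KK93]{KK93}
D.~Kim and R.~Kusner.
\newblock Torus knots extremizing the M\"obius energy.
\newblock {\em Experiment. Math.}, 2(1):1--9, 1993.

\bibitem[KS98]{KS98}
R.~B. Kusner and J.~M. Sullivan.
\newblock M\"obius-invariant knot energies.
\newblock In {\em Ideal knots}, pages 315--352. World Sci. Publ., River Edge, NJ, 1998.

\bibitem[LR18]{LR18}
P.~Laurain and T.~Rivi\`ere.
\newblock Energy quantization of Willmore surfaces at the boundary of the moduli space.
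\newblock {\em Duke Math. J.}, 167(11):2073--2124, 2018.

\bibitem[Lew29]{L29}
H.~Lewy.
\newblock Neuer Beweis des analytischen Charakters der L\"osungen elliptischer Differentialgleichungen.
\newblock {\em Math. Ann.}, 101(1):609--619, 1929.

\bibitem[MW26]{MW26}
D.~Martino and Y.~Wang.
\newblock Comparing the M\"obius and the Loewner energy of a Jordan curve.
\newblock arXiv:2611.41436, 2026.

\bibitem[Men84]{M84}
W.~Menasco.
\newblock Closed incompressible surfaces in alternating knot and link complements.
\newblock {\em Topology}, 23(1):37--44, 1984.

\bibitem[Mil50]{M50}
J.~W. Milnor.
\newblock On the total curvature of knots.
\newblock {\em Ann. of Math. (2)}, 52:248--257, 1950.

\bibitem[Mor58]{M58}
C.~B. Morrey, Jr.
\newblock On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I.
\newblock {\em Amer. J. Math.}, 80:198--218, 1958.

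\bibitem[O'H91]{OH91}
J.~O'Hara.
\newblock Energy of a knot.
\newblock {\em Topology}, 30(2):241--247, 1991.

\bibitem[O'H19]{OH20}
J.~O'Hara.
\newblock M\"obius invariant metrics on the space of knots.
\newblock arXiv:1905.06098, 2019.

\bibitem[Par96]{P96}
T.~H. Parker.
\newblock Bubble tree convergence for harmonic maps.
\newblock {\em J. Differential Geom.}, 44(3):595--633, 1996.

\bibitem[Rei12]{R12}
P.~Reiter.
\newblock Repulsive knot energies and pseudodifferential calculus for O'Hara's knot energy family $E^{(\alpha)}$, $\alpha\in[2,3)$.
\newblock {\em Math. Nachr.}, 285(7):889--913, 2012.

\bibitem[SV21]{SV21}
D.~Steenebr\"ugge and N.~Vorderobermeier.
\newblock On the analyticity of critical points of the generalized integral Menger curvature in the Hilbert case.
\newblock arXiv:2103.07383, 2021.

\bibitem[Vor19]{V20}
N.~Vorderobermeier.
\newblock On the regularity of critical points for O'Hara's knot energies: From smoothness to analyticity.
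\newblock arXiv:1904.13129, 2019.

\end{thebibliography}

\end{document}
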